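# Finite Generation of Monodromy Kernels for Hypersurfaces of Large Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fundamental group of the space of smooth hypersurfaces of degree $d$ in $\mathbb P^{n+1}$ acts on their primitive cohomology. Carlson and Toledo showed that the kernel is almost always large, and asked when it is finitely generated. We prove that it is finitely generated in every dimension $n\ge1$ as soon as $d$ is sufficiently large. This is the analogue for hypersurfaces of Johnson's theorem on the Torelli group. The same conclusion holds for the action of the corresponding affine group on the Milnor lattice.

## 1. Introduction

Let $U_{d,n}$ be the space of smooth complex hypersurfaces of degree $d$ in $\mathbb P^{n+1}$, and put $\Phi_{d,n}=\pi_1(U_{d,n})$. Monodromy on primitive cohomology gives an exact sequence
$$1\longrightarrow K_{d,n}\longrightarrow\Phi_{d,n}\longrightarrow\Gamma_{d,n}\longrightarrow1.$$
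Beauville [3], building on work of Ebeling [11] and Janssen [16], identified $\Gamma_{d,n}$ as an explicit arithmetic group. The kernel is the fundamental group of the space of hypersurfaces with marked cohomology. The basic result about it is due to Carlson and Toledo [7]. They call a group *large* if it has a Zariski-dense representation in a noncompact semisimple group.

**1.1. Theorem (Carlson–Toledo).** *The group $K_{d,n}$ is large for $d\ge3$, unless $(d,n)$ is $(3,0)$ or $(3,1)$.*

Their paper ends by asking when $K_{d,n}$ is finitely generated. We answer this in every dimension, for all but finitely many degrees.

**1.2. Theorem.** *For every $n\ge1$ there is a $d_0(n)$ such that $K_{d,n}$ is finitely generated for all $d\ge d_0(n)$.*

Some condition on $d$ is necessary. By the Torelli theorem, marked quartic surfaces fiber over the complement of an infinite, locally finite hyperplane arrangement in a bounded domain. Linking numbers with the hyperplanes map $K_{4,2}$ onto a free abelian group of infinite rank. We do not determine the exceptional degrees.

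Finite generation is automatic when $\Gamma_{d,n}$ is finite, and $K_{3,1}$ is finite by Dolgachev and Libgober [9]. We know of no earlier proof in any other case. For plane curves, the kernel of the finer monodromy in the mapping class group has been studied by Harris [15] and Salter [26].

The model for Theorem 1.2 is Johnson's theorem [17] on the Torelli group of a surface. His generators come from disjoint homologous curves, for which we have no substitute. The difficulty already appears for the hyperelliptic Torelli group, whose abelianization was recently shown to be finitely generated by Luo and Watanabe [19].

Several ideas below are borrowed.

- From Ershov–He [12] and Church–Ershov–Putman [8] we take the use of commuting elements in general position to compute Bieri–Neumann–Strebel invariants.
- Control of unipotent orbits is the key to Gaifullin's work [13] on the homology of Torelli groups. In [19] it is combined with point pushing. Sections 6–10 can be read as a nonabelian, higher-dimensional version of that plan.
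- Checking connectivity on generators is Putman's device [24].
- Section 10 is modeled on stability arguments for $K_2$.

## 2. Outline of the proof

Put $N=n+1$. Let $\mathcal A$ be the affine space of polynomials $x_1^d+\dots+x_N^d+(\text{terms of lower degree})$. Let $G=G_{d,n}$ be the fundamental group of the set of those with smooth zero locus. The natural map $G\to\Phi_{d,n}$ is onto [18].

The homology $V$ of the zero locus in degree $n$ is the Milnor lattice. Its quotient $\bar V$ by the radical is the primitive homology of the projective closure. We extend the monodromy by the identity to the double of the Milnor fiber. The middle homology $\hat V$ of the double, modulo torsion, is nondegenerate and contains $V$. Write
$$1\longrightarrow T\longrightarrow G\stackrel{\rho}{\longrightarrow}\Gamma\longrightarrow1$$
for the action on $\hat V$.

**2.1. Theorem.** *For fixed $n\ge1$ and large $d$, the group $T$ is finitely generated.*

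The kernels of $G$ on $V$ and on $\bar V$ are extensions by $T$ of groups of unipotent integer matrices. Hence they too are finitely generated. The second maps onto $K_{d,n}$, which gives Theorem 1.2.

We prove Theorem 2.1 by induction on $n$. Throughout, $d$ is large compared with all other constants, and we fix $r=1000$.

Call a subset of $T$ *bounded* if it lies in a finitely generated subgroup of $T$. Call a subgroup $\Gamma'\subset\Gamma$ *tame* if every finitely generated subgroup of $\rho^{-1}(\Gamma')$ meets $T$ in a bounded set. Tameness passes to subgroups and to commensurable groups. Our goal is to show that $\Gamma$ is tame.

Suppose that the only singularity of $\{f=0\}$, for some $f\in\mathcal A$, is an ordinary $k$-fold point. The loops near $f$, joined to the base point, form a *local group of multiplicity $k$* in $G$. It is generated by $(k-1)^N$ meridians on a line $\tilde f+s$, $s\in\mathbb C$, with $\tilde f$ general and close to $f$. So it varies in a locally constant way with $f$. The set of such $f$ is connected, and therefore all local groups of multiplicity $k$ are conjugate.

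**2.2. Proposition.** *For fixed $k$ and large $d$, a local group of multiplicity $k$ meets $T$ in a bounded set.*

This is proved in Sections 6 and 7 by moving a hyperplane section. It is the only place where the induction hypothesis is used.

For $X\subset V$, say that an isometry $\gamma$ of $\hat V$ is *supported in $X$* if $(\gamma-1)\hat V$ lies in the rational span of $X$. Let $\Gamma_X$ be the group of such elements of $\Gamma$. A tuple $\mathbf e=(e_1,\dots,e_s)$ in $V$ defines a map
$$\phi_{\mathbf e}:V\to\mathbb Z^s,\qquad z\mapsto\big((e_1,z),\dots,(e_s,z)\big).$$
The tuple is *unimodular* if this map is onto. All our tuples have $s\le r$.

**2.3. Proposition.** *If $\mathbf e$ is unimodular, then $\Gamma_{\mathbf e}$ is tame.*

This is deduced from Proposition 2.2 in Sections 8 and 9. The last step, in Section 10, uses only the arithmetic of $V$.

**2.4. Criterion.** *If $\Gamma_{\mathbf e}$ is tame for every unimodular tuple $\mathbf e$, then $\Gamma$ is tame.*

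We shall use Nori's lemma [21, Lemma 1.5]. Let $Y\to Z$ be a dominant map of smooth connected varieties with connected general fiber $F$. If every fiber outside codimension two contains a smooth point of the map, then $\pi_1F\to\pi_1Y\to\pi_1Z\to1$ is exact.

In particular, take a hypersurface in $\mathbb C^a\times\mathbb C$ without vertical components. The fundamental group of its complement is generated by the loops in any vertical line which meets it in the generic number of points.

## 3. Meridians and chords

We need a symmetric form of the generators of Pham [22] and Lönne [18].

Let $\mathcal P$ be the set of monic polynomials of degree $d$ in one variable whose critical values have positive real part. Any compact family in $\mathcal P$ contracts to $x^d+1$: add a large constant, then scale away the middle coefficients. So the roots are labeled by $\mathbb Z/d$, and we picture them as the vertices of a regular polygon. The sums $\sum p_\nu(x_\nu)$ with $p_\nu\in\mathcal P$ serve as base point for $G$.

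A *chord* is a segment joining two vertices. The *edge* $j$ is the chord from $j-1$ to $j$.

Suppose that $p$ has $d-1$ distinct critical values on the imaginary axis. Each such value $a$ determines a chord, namely the pair of roots of $p-a+\epsilon$ that merge as $\epsilon\downarrow0$. Taken in order, these transpositions have product the rotation of the polygon. By Riemann's existence theorem every such factorization occurs, with arbitrary values in that order. Every noncrossing tree of chords can be ordered so as to give a factorization. See [5, 10] for this dictionary.

Consider the polynomials with one double root, of given chord, whose other critical values have positive real part. They form a connected set, as one sees by merging the other values. Given chords $\alpha=(\alpha_1,\dots,\alpha_N)$, choose such a $p_\nu$ for each $\alpha_\nu$. Then $\sum p_\nu(x_\nu)=0$ has exactly one singularity, a node. Approaching it from the base region defines a meridian $t(\alpha)\in G$. For a tuple of edges $j\in(\mathbb Z/d)^N$ we write $t_j$.

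A *box* is a product $P=\prod P_\nu$ of subsets of $\mathbb Z/d$. Let $G_P$ be generated by the $t(\alpha)$ for which each $\alpha_\nu$ has its ends in $P_\nu$.

**3.1. Lemma.**

*(a) The $t_j$ with all $j_\nu\ne0$ generate $G$.*

*(b) If all chords but one are fixed, the $t(\alpha)$ are the images of the half twists about the remaining chord under a homomorphism from the braid group. In particular $G_P$ is generated by chords joining successive elements of the $P_\nu$.*

*(c) If $\alpha_\nu$ and $\alpha'_\nu$ are disjoint for some $\nu$, then $t(\alpha)$ and $t(\alpha')$ commute.*

*(d) If every $P_\nu$ has $k$ elements, then $G_P$ is a local group of multiplicity $k$.*

**Proof.** Take $p_\nu$ with critical values on the imaginary axis, and put $f=\sum p_\nu$. On the line $f+s$, approach each singular member horizontally from the right. The resulting meridian is the $t(\alpha)$ given by the chords of the critical point. Indeed, one can push the other critical values slightly to the right.

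For (a), use the tree of edges $1,\dots,d-1$ with general values.

For (b), make the nonzero critical values in the fixed variables very large. The sum is then singular exactly when the remaining polynomial has a multiple root.

For (c), we may assume by (b) that the chords in the other directions are edges. Choose factorizations containing both chords in each direction. The disjoint chords $\alpha_\nu,\alpha'_\nu$ can be made consecutive, in either order. So the values can be chosen to give the two critical points of $f$ the same value, with no other coincidence there. The two meridians then come from a normal crossing of the discriminant.

For (d), make the chords joining successive elements of $P_\nu$ consecutive in the factorization, and merge their values to $0$. ∎

By the Thom–Sebastiani formula [2, 22], $V$ is the group of integer arrays $e(i)$, $i\in(\mathbb Z/d)^N$, with sum zero along every coordinate line. The vanishing cycle of $t(\alpha)$ is the tensor product of the differences of the ends of the chords. Write $\delta_j$ for that of $t_j$, and $\mathbf 1=(1,\dots,1)$. Up to an overall sign,
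$$(e,\delta_j)=e(j)-e(j-\mathbf 1).\tag{3.1}$$
The vanishing cycles of $G_P$ span the group $V_P$ of arrays supported in $P$.

## 4. Vanishing lattices

For $n$ even put $q(y)=(y,y)/2$. For $n$ odd let $q$ be the invariant quadratic form mod $2$ on $V$ which is $1$ on vanishing cycles. A *hyperbolic pair* $f,f^*$ has $(f,f^*)=1$ and $q(f)=q(f^*)=0$. It spans a plane $\mathbb H$. For $y$ orthogonal to the pair, the *Eichler transformation* is
$$E(f,y)z=z+(z,f)y-(-1)^n(z,y)f-q(y)(z,f)f.$$
For $n$ odd, $q(y)$ is lifted to an integer.

The transformations between different planes of $\mathbb H^k$ generate $SL_k(\mathbb Z)$, acting on either isotropic half. Apply Euclid's algorithm to one half and then to the other. This gives:

$(*)$ *If $\mathbb H^k\subset V$, any $s$ vectors can be made orthogonal to $k-2s$ of the planes by such transformations.*

Fix $c_0$ so large that an ordinary $c_0$-fold point deforms to a fiber with $4r$ singularities of type $E_6$ ($n$ odd) or $U_{12}$ ($n$ even). Its Milnor lattice then contains $\mathbb H^{4r}$. A *cube* is a box all of whose sides have $c_0$ elements.

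Call $S\subset G$ *ample* if it is generated by meridians whose vanishing cycles lie in one $S$-orbit up to sign, and it contains a local group of multiplicity $c_0$. Its *lattice* $L$ is the span of these cycles. For instance $G_P$ is ample if $P$ contains a cube.

**4.1. Theorem (Ebeling [11], Janssen [16]; see also [3]).** *An ample group induces on its lattice $L$ all isometries which act trivially on the cokernel of $L\to L^*$, and which have real spinor norm one ($n$ even) or preserve $q$ ($n$ odd).*

Here $L$ may be degenerate, and we need the action on $\hat V$.

**4.2. Corollary.** *The group $\rho(S)$ contains $E(f,y)$ for every hyperbolic pair in $L$ and every $y\in L$ orthogonal to it, for a suitable lift of $q(y)$. It has finite index in the group of all isometries of $\hat V$ supported in $L$.*

**Proof.** The isometries supported in $L$ and trivial on $L$ are central among those supported in $L$. They form a lattice in the exterior or symmetric square of $\operatorname{rad}L$. So $\rho(S)$ contains the commutators of Eichler transformations of $L$.

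Take a pair $f_1,f_1^*$ orthogonal to $f,f^*,y$. The commutator of $E(f,f_1)$ and $E(f_1^*,y)$ has the form $E(f,\pm y+af_1^*)$. Taking first for $y$ a member of a third pair, where $a=0$, and then a general $y$, gives the first assertion.

The commutators of $E(f,y)$ and $E(f^*,y')$ with $y,y'\in\operatorname{rad}L$ span a subgroup of finite index in the central lattice. This gives the second. ∎

Thus $\Gamma$, all $\Gamma_X$ and all $\rho(S)$ are arithmetic, hence finitely presented.

**4.3. Lemma.** *Let $S$ be ample with lattice $L$, let $Q,Q'$ be cubes with $V_Q,V_{Q'}\subset L$, and let $\mathbf e$ be a tuple in $V$.*

*(a) If $V_Q\perp V_{Q'}$, there is $h\in S$ with $\phi_{h\mathbf e}(V_Q)=\phi_{h\mathbf e}(V_{Q'})=\phi_{\mathbf e}(L)$. The same holds with one cube.*

*(b) If $y_i=\sum_k(e_i,p_k)z_k$ with $p_k,z_k\in L$, there is $h\in S$ with $he_i\in e_i+y_i+V_Q$ for all $i$.*

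**Proof.** By $(*)$, make $\mathbf e$ orthogonal to $r$ pairs $f_j,f_j^*$ in $V_Q$. Choose $w_1,\dots,w_r\in L$, orthogonal to these pairs, whose images generate $\phi_{\mathbf e}(L)$. The transformations $E(f_j,w_j)$ add $\pm(e_i,w_j)f_j$ to $e_i$. Afterwards the images of the $f_j^*$ generate $\phi_{\mathbf e}(L)$. Doing this in both cubes at once proves (a).

With one cube, the new vectors $e_i'$ differ from the $e_i$ by elements of $V_Q$. We can write $y_i=\sum_j(e_i',f_j^*)z_j'$ with $z_j'\in L$. Modulo $V_Q$ the $z_j'$ are orthogonal to the chosen pairs. Now apply the $E(f_j^*,z_j')$. ∎

## 5. Kernels and trees

**5.1. Lemma.** *Let $\pi$ be a homomorphism defined on $S=\langle S_1,S_2\rangle$. Suppose that $\pi(S_1\cap S_2)$ has finite index in $\pi(S)$. Then $\ker\pi$ is generated by finitely many elements and finitely many conjugates of the groups $S_i\cap\ker\pi$.*

**Proof.** We may replace $S$ by the amalgam of $S_1$ and $S_2$ over their intersection. The kernel acts on the Bass–Serre tree with finite quotient. ∎

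**5.2. Theorem (Bieri–Neumann–Strebel [4], Brown [6]).** *Let $S$ be finitely generated and let $\tau$ map $S$ to an abelian group. Then $\ker\tau$ is finitely generated if and only if the following holds. For every nonzero real character $\chi$ of $S$ factoring through $\tau$, every action of $S$ on an $\mathbb R$-tree with translation length $|\chi|$ has an invariant line.*

We use three standard facts about such actions, which we take to be minimal.

- Commuting hyperbolic elements have the same axis.
- A finitely generated normal subgroup on which $\chi$ vanishes acts trivially.
- A normal subgroup on which $\chi$ does not vanish acts minimally. Its centralizer acts trivially unless the tree is a line.

## 6. Moving a hyperplane section

Fix a large even $m$, independent of $d$. Let $\mathcal F$ be the affine space of forms $F(x_0,x_1,z_1,\dots,z_n)$ of degree $m$ with $F(0,0,z)=\sum z_i^m$. Write $Y=\{F=0\}$ and $H=\{x_0=0\}$. The conditions that $Y$, respectively $Y\cap H$, be singular define irreducible hypersurfaces $\Delta,\Delta'\subset\mathcal F$. Put
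$$\Pi=\pi_1(\mathcal F-\Delta-\Delta'),\qquad G'=G_{m,n-1}.$$

**Generators.** In the chart $w=x_0/x_1$, $y=z/x_1$, consider the sums $p(w)+g(y)$ with $g=\sum g_\nu(y_\nu)$. Section 3 applies if we count $w=0$ as an extra critical point of $p$. Equivalently, use the even polynomial $p(v^2)$ and centrally symmetric chords.

In the first direction we now have the edges of an $m$-gon and the radii from its center. For $j\in(\mathbb Z/m)^n$, the edge $i$ gives a meridian $t_{i,j}$ of $\Delta$. The radius to vertex $i$ gives a meridian $b_{i,j}$ of $\Delta'$. Put $b_j=b_{0,j}$.

The proof of Lemma 3.1 shows that the $b_j$ and the $t_{i,j}$ with $i\ne0$ generate $\Pi$. It also shows that meridians with disjoint chords in some direction commute. For the generators just listed, each such relation comes from a normal crossing of $\Delta\cup\Delta'$.

**Two normal subgroups.** Restriction to $H$ gives a surjection $\Pi\to G'$. Its kernel $M$ is the normal closure of the meridians of $\Delta$. It has a section $\sigma$, given by $g\mapsto p+g$, where $p(0)=0$ and the true critical values of $p$ are very large. This section sends $t_j$ to $b_j$.

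The second normal subgroup $B$ comes from moving $H$ while $Y$ stays fixed.

- For $n\ge2$, it consists of the loops obtained from a general $F$ by the substitutions $x_0\mapsto x_0+ax_1$, $a\in\mathbb C$.
- For $n=1$, we allow all substitutions in $GL_3(\mathbb C)$ which carry $F$ into $\mathcal F-\Delta-\Delta'$.

In both cases $B$ is finitely generated. By Nori's lemma, applied to the space of pairs (form, substitution), it is normal. It contains the meridians of $\Delta'$, hence $\sigma(G')$. For $n\ge2$ it is generated by finitely many of them.

**The action on homology.** Put $W=H_n(Y-H,\mathbb Q)$. Its radical $W_0$ is the primitive homology of $Y\cap H$, and $\bar W=W/W_0$ is that of $Y$. The group $B$ acts trivially on $\bar W$, and $M$ acts trivially on $W_0$.

Let $B_1$ be the kernel of $B$ on $W_0$, so that $B\cap M\subset B_1$. An element acting trivially on $\bar W$ and $W_0$ acts on $W$ as $1+\tau$, with
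$$\tau\in\operatorname{Hom}(\bar W,W_0).$$
This representation of $\Pi$ is irreducible. For $n\ge2$ it stays irreducible under the identity component of the Zariski closure, by Theorem 4.1.

Some commutator $u=[t_{1,j},b_{j'}]$ has $\tau(u)\neq0$. Otherwise the $b_j$ would fix the vanishing cycles of all the generators $t_{i,j}$. The span of these cycles would be $\Pi$-invariant, hence all of $W$. But the $b_j$ act nontrivially on $W_0$. By irreducibility, $\tau(B\cap M)$ is a lattice in $\operatorname{Hom}(\bar W,W_0)$.

**6.1. Lemma.** *The group $B_1$ is finitely generated.*

**Proof.** For $n=1$ it has finite index in $B$. Let $n\ge2$. By the induction hypothesis, the kernel of $S_0=\sigma(G')$ on $W_0$ is finitely generated.

We claim that for each generator $t$ of $\Pi$, the image of $S_0\cap tS_0t^{-1}$ in $GL(W_0)$ has finite index in that of $S_0$. Only $t=t_{1,j}$ needs an argument.

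Say that the critical value of the edge $1$ lies above that of the radius. In each of the other directions choose a path of $m-1$ edges in which $j_\nu$ has the lowest value. For any other tuple $j'$ from these paths, the values can be adjusted so that $t_{1,j}$ and $b_{j'}$ come from a normal crossing.

So $t$ commutes with all but one corner of a set of generators as in Lemma 3.1(a). The remaining generators give an ample subgroup of $G'$, whose lattice consists of the arrays vanishing at one point. The radical of the Milnor lattice of $G'$ is nonzero and translation invariant, so it is not contained in this lattice. Hence the lattice spans $W_0$, and Corollary 4.2 proves the claim.

Now $B$ is generated by finitely many conjugates of $S_0$. Join them to $S_0$ by conjugating by one generator at a time, and apply Lemma 5.1 at each step. ∎

**6.2. Proposition.** *There is a finitely generated group $\hat B$, with $B_1\subset\hat B\subset\Pi$, which acts trivially on $\bar W$ and $W_0$, and on which $\tau$ has finitely generated kernel.*

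**Proof for $n\ge2$.** Take $\hat B=B_1$. Translate $u$ far in the first $y$-direction to get $u'$. Then $u,u'$ commute, and each generator of $\Pi$ commutes with one of them. So the conjugates of $u$ and $u'$ form a connected graph, with edges given by commutation.

Let $a_i$ be generators of $B_1$. Choose a finite connected subgraph containing $u$ and the $a_iua_i^{-1}$. Given a character $\chi$ as in Theorem 5.2, irreducibility provides $g\in\Pi$ such that $\chi$ is nonzero on the $g$-conjugate of every vertex.

In an action with length $|\chi|$, these conjugates have a common axis. It is preserved by the generators $ga_ig^{-1}$ of $B_1$. So Theorem 5.2 applies.

**Proof for $n=1$.** Since $m$ is even, the image of $\Pi$ in the mapping class group of $Y$ is the stabilizer of an $(m-3)$-spin structure, by Salter [25]. So it contains the Johnson kernel $\mathcal K$. Both $\mathcal K$ and its version $\mathcal K_*$ with a marked point are finitely generated [8]. Since $\Pi=MB$, we can lift generators of $\mathcal K$ to $M$. Let $\hat B$ be generated by $B_1$ and these lifts.

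The space $W_0$ is spanned by small circles $\varepsilon_a$ about the $m$ points $p_a$ of $Y\cap H$. A character has the form $\chi(\xi\otimes\varepsilon_a)=\xi(v_a)$, where $v_a\in\bar W\otimes\mathbb R$ and $\sum v_a=0$. Consider a minimal action of $\hat B$ with length $|\chi\tau|$.

*Case 1: all the $v_a$ except $v_1$ are equal.* Then $\chi\tau$ is a component of the monodromy of the divisor $mp_1-Y\cdot H$. Multiplying this divisor by $m-3$ gives $(\deg K_Y)p_1-K_Y$. So $\chi\tau$ factors through the Chillingworth homomorphism on the Torelli group of $(Y,p_1)$, which vanishes on $\mathcal K_*$; see [14].

Consider the space of substitutions together with a chosen point of $Y\cap H$. It maps onto $Y$ with smooth irreducible fibers. By Nori's lemma, the point-pushing map $B_1\to\pi_1(Y,p_1)$ has finitely generated kernel and image of finite index.

The kernel of this map acts trivially on the tree. Suppose that the tree is not a line. The elements of $\hat B$ which are trivial in the mapping class group of $(Y,p_1)$ centralize the image of $B_1$, so they too act trivially.

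The action therefore factors through a subgroup of finite index in $\pi_1(Y)\cdot\mathcal K_*$. Its intersection with $\mathcal K_*$ is finitely generated and killed by $\chi\tau$, so acts trivially. The quotient is abelian, and the tree is a line after all.

*Case 2: all other characters.* Let $R_j$ be the group generated by the $t_{i,j}$ and $b_{i,j}$ for all $i$. The groups $R_j$ and $R_{j'}$ commute if the edges $j,j'$ are disjoint.

On $Y$, the element $t_{i,j}$ is a Dehn twist, and $b_{i,j}$ is a half twist about an arc crossing its curve once. Hence $u_{i,j}=[t_{i,j},b_{i,j}]$ has
$$\tau(u_{i,j})=\xi\otimes(\varepsilon_j-\varepsilon_{j-1}),\qquad \xi\ne0.$$
Let $\mathcal U_j$ be the set of $R_j$-conjugates of the $u_{i,j}$.

For $g\in\Pi$, call the edge $j$ *live* if the points $g(p_{j-1}),g(p_j)$ carry different vectors $v_a$. Form the graph whose vertices are the elements of the sets $g\,\mathcal U_jg^{-1}$ with $j$ live for $g$, and whose edges are given by commutation.

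As we are not in Case 1, each $g$ has two disjoint live edges. The graph of disjointness on its live edges has exactly one component with more than one vertex. So $g$ determines a component $\mathcal C(g)$ of our graph. We claim that it does not depend on $g$.

First, $\mathcal C(gt_{i,k})=\mathcal C(g)$, because $t_{i,k}$ commutes with $u_{i',j}$ for $i'$ far from $i$.

Next, fix $p$ and let the polynomial in $y$ perform the half twist about the edge $k$ on a very large scale. This gives $h_k\in R_k$, a product of $b_k$ and the $t_{i,k}$ with $i\neq0$. So we may use $h_k$ as a generator in place of $b_k$. Transporting a double root shows that $h_{k+1}h_k$ conjugates $\mathcal U_{k+1}$ to $\mathcal U_k$.

Multiplication by $h_k^{\pm1}$ can change liveness only at $k\pm1$. Suppose that some live edge is disjoint from $k$. Then one such edge belongs to the distinguished component both before and after, and $\mathcal C(gh_k^{\pm1})=\mathcal C(g)$.

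Otherwise $k-1$ and $k+1$ are live. The previous case then gives $\mathcal C(gh_{k+1}^{-1})=\mathcal C(g)$. The edges $k,k+2$ are live for $gh_{k+1}^{-1}$, and
$$h_k\,\mathcal U_{k+1}h_k^{-1}=h_{k+1}^{-1}\,\mathcal U_kh_{k+1}.$$
Hence $\mathcal C(gh_k)=\mathcal C(g)$, and the claim follows.

The group $M$ fixes the points $p_a$ and is Zariski-dense in $Sp(\bar W)$. So any finite set of vertices has an $M$-conjugate on which $\chi\tau$ is nowhere zero. As for $n\ge2$, it follows that $B_1$ has an invariant line. So does $\hat B$. ∎

## 7. Local kernels

We first map $\Pi$ to $G$. To $F\in\mathcal F$ and $\lambda\ne0$ associate the polynomial
$$F(1,x_1,z)+\lambda x_1^{m+1}=x_1^m\big(F(w,1,y)+\lambda/w\big).\tag{7.1}$$
This is a deformation of $\lambda x_1^{m+1}+\sum z_i^m$ by terms of lower weight.

If $F\notin\Delta\cup\Delta'$ and $\lambda$ is small, its zero locus is smooth. Indeed, in a bounded region it is close to $Y-H$. On the scale $1/\lambda$ it is close to the zero locus of $F(0,x_1,z)+x_1^{m+1}$, which is smooth away from the origin by Euler's identity.

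Choose a member of $\mathcal A$ whose only singularity has principal part $x_1^{m+1}+\sum z_i^m$. A compact family of smooth deformations (7.1) can be shrunk by the weighted $\mathbb C^*$-action and inserted there. This defines
$$\iota:\Pi\longrightarrow G.$$

By Nori's lemma, $M$ is generated by loops with $F|_H$ fixed. So $\iota(M)$ is a local group of multiplicity $m$. Its vanishing cycles span a copy of $W$ in $V\otimes\mathbb Q$, on which $\Pi$ acts as before.

**7.1. Lemma.** *There is a subgroup $C\subset G$, commuting with $\iota(M)$, whose image has finite index in the pointwise stabilizer of $W$ in $\Gamma$.*

**Proof.** Let $f\in\mathcal A$ have the ordinary $m$-fold point, placed at the origin. Let $\mathcal A_0$ be the affine subspace of polynomials with the same $m$-jet there. Take the loops in $\mathcal A_0$ along which no further singularity appears, and smooth the origin. They form an ample group $C$ which commutes with the local group.

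By Corollary 4.2 it suffices to show that the lattice of $C$ spans $V\cap W^\perp$ rationally. This space is the image of $H_n(\{f=0\}-0)$. So we must show that a class in $H^n(\{f=0\}-0,\mathbb Q)$ which kills all vanishing cycles is zero.

Let $\pi:\mathcal Y\to\mathcal A_0$ be the family of zero loci with the origin removed. It is locally trivial near the origin and near infinity, and its singularities are isolated. So $R^i\pi_*\mathbb Q$ is constant for $i<n$, and our class extends to a section of $R^n\pi_*\mathbb Q$.

As $\mathcal A_0$ is contractible, the class comes from $H^n(\mathcal Y)$. But $\mathcal Y$ is an affine bundle over $\mathbb C^{n+1}-0$, so this group is zero. ∎

**7.2. Lemma.** *The set $\iota(B\cap M)\cap T$ is bounded.*

**Proof.** Put $\hat M=\hat B\cap M$. The group $\tau(\hat M)$ has finite index in $\tau(\hat B)$. By Lemma 7.1 we may therefore replace $\hat B$ by a subgroup of finite index, containing $\hat M$, for which
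$$\rho\iota(\hat B)\subset\rho\iota(\hat M)\,\rho(C).$$

We have $\hat B=\hat M\rtimes\sigma(K')$ for a subgroup $K'\subset G'$. Choose a finite generating set consisting of elements $m_i\in\hat M$ and $\sigma(k_j)$. Choose $c_j\in C$ so that $\rho(\iota\sigma(k_j)c_j)\in\rho\iota(\hat M)$. Let $S$ be generated by the $\iota(m_i)$ and the $\iota\sigma(k_j)c_j$.

Then $S$ contains $\iota(\hat M)$ as a normal subgroup, and the two have the same image in $\Gamma$. Corresponding words in $S$ and $\hat B$ induce the same automorphism of $\iota(\hat M)$ and have the same value of $\tau$.

Suppose that $S$ acts minimally, with length $|\chi\tau|\ne0$, on a tree which is not a line. The centralizer of $\iota(\hat M)$ acts trivially. So $\hat B$ acts on the same tree with length $|\chi\tau|$, contrary to Proposition 6.2. Hence $S_1=\ker(\tau|S)$ is finitely generated.

The group $\rho(S_1)$ is supported in $W$ and fixes $W$, so it is abelian. Adjoin to $S_1$ finitely many elements of $C$ whose images generate a subgroup of finite index in $\rho(S_1)$. Call the result $S_2$.

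A nonzero character of $\rho(S_2)$ is nonzero on one of the new elements. That element centralizes the normal subgroup $S_1\cap\iota(\hat M)$, on which the character is also nonzero. So the corresponding trees are lines, and $S_2\cap T$ is finitely generated. It contains $\iota(B\cap M)\cap T$. ∎

**Proof of Proposition 2.2.** We may assume $k\ge c_0$. Take $m$ much larger than $k$. Let $\Pi_0\subset M$ be generated by the $t_{i,j}$ with $2\le i\le k$ and $1\le j_\nu\le k-1$. These meridians belong to an ordinary $k$-fold point of $Y$ off $H$. So $S=\iota(\Pi_0)$ is a local group of multiplicity $k$.

Put $T_0=S\cap T$, and consider the subgroup
$$\Omega=\{\,g\in G:\ \text{the set of commutators }[g,\kappa],\ \kappa\in T_0,\text{ is bounded}\,\}.$$
It contains the centralizer of $S$. By Lemma 7.2 it contains $\iota(B)$. We shall show that it contains $S$.

At a general point of $\Delta'$ the local equation is $a+a'w+\sum y_i^2$, with $a'\neq0$. Adding $\lambda/w$ gives two critical values, close to $a\pm2\sqrt{a'\lambda}$. So near $\Delta'$ the discriminant of (7.1) has two sheets.

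Thus a path ending at a general point of $\Delta'$ determines a subgroup of $G$, generated by the two nearby meridians. This subgroup does not change when the end point slides through general points of $\Delta'$. Let $\Lambda_j$ be the subgroup belonging to $b_j$. We have two facts.

1. The $\Lambda_j$ are conjugate under $\iota\sigma(G')\subset\iota(B)$, since the discriminant for $G'$ is irreducible.
2. If $t_{i,j'}$ and $b_j$ come from a normal crossing, then $\iota(t_{i,j'})$ centralizes $\Lambda_j$.

Let $\Lambda$ be generated by the $\iota(B)$-conjugates of $\Lambda_j$. By the first fact it does not depend on $j$. By the second, $S$ centralizes $\Lambda_j$, so $\Lambda\subset\Omega$. Each generator $t_{i,j'}$ centralizes some $\Lambda_j$, so $\iota(\Pi)$ normalizes $\Lambda$.

Finally take $F(w,1,y)=p(w)+g(y)$, where $g$ has the node $j$ and its other critical values are very large. Then (7.1) is singular exactly when $wp(w)+\lambda$ has a multiple root. The group $\Lambda_j$ contains a half twist $s$ exchanging the new small root with the root labeled $0$. The element $t=\iota(t_{1,j})$ exchanges the roots labeled $0$ and $1$.

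Their arcs meet only at one end, so $sts=tst$. Thus $t=s(tst^{-1})s^{-1}\in\Lambda$. Taking $\Pi$-conjugates, we obtain $S\subset\iota(M)\subset\Lambda\subset\Omega$.

The group $[S,T_0]$ is generated by the $[g^{\pm1},\kappa]$, with $g$ in a finite generating set of $S$ and $\kappa\in T_0$. So it is bounded. Since $\rho(S)$ is finitely presented, $T_0/[S,T_0]$ is finitely generated. Hence $T_0$ is bounded. ∎

## 8. Tameness in boxes

Let $X\subset V\otimes\mathbb Q$ have dimension at most $r$. A *lift* of $\Gamma_X$ is a finitely generated subgroup $S\subset G$ such that $\rho(S)$ has finite index in $\Gamma_X$ and $S\cap T$ is bounded.

Two lifts are *equivalent* if together they generate a lift. By Lemma 5.1 this is an equivalence relation. Conjugation by $g\in G$ sends a class $\theta$ for $X$ to a class $g\theta$ for $gX$.

**8.1. Lemma.** *Let $S\subset\rho^{-1}(\Gamma_X)$ be finitely generated. If some class of lifts is invariant under $S$, or under $T$, then $S\cap T$ is bounded.*

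**Proof.** Let $S_0$ be in the class. Passing to a subgroup of finite index which contains $S\cap T$, we may assume $\rho(S)\subset\rho(S_0)$. Write the generators of $S$ as $a_i\kappa_i$, with $a_i\in S_0$ and $\kappa_i\in T$.

Each $\kappa_i$ preserves the class, so the commutators $[a,\kappa_i]$ with $a\in S_0$ form a bounded set. Together with $S_0\cap T$ and the $\kappa_i$, they generate a group containing $S\cap T$. ∎

Call a box $P$ containing a cube *tame* if, for all such $X\subset V_P\otimes\mathbb Q$, every finitely generated subgroup of $G_P\cap\rho^{-1}(\Gamma_X)$ meets $T$ in a bounded set.

By Corollary 4.2 there are then lifts inside $G_P$. They form a single class $\theta_P(X)$, which is $G_P$-equivariant. If $P,P'$ are tame and $P\cap P'$ contains a cube, then
$$\theta_P(X)=\theta_{P'}(X)\quad\text{whenever both are defined,}\tag{8.1}$$
because there is a lift in $G_{P\cap P'}$.

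**8.2. Proposition.** *Let $P$ contain a cube, and let each side be $\mathbb Z/d$ or a proper interval. Suppose that at least one side is an interval, and that the intervals have at most $d-2$ elements in all. Then $P$ is tame.*

**Proof.** We induct on the number of sides equal to $\mathbb Z/d$, and then on the total length of the intervals. Put $c_1=2(c_0+N+2)$. If all sides have at most $c_1$ elements, use Proposition 2.2 and Lemma 3.1(d).

Otherwise we choose a direction $\nu$, two subsets $A,A'\subset P_\nu$, and two boxes $Z,Z'$.

- Suppose that some $P_\nu=[1,k]$ has $k>c_1$. Let $A$ be its last $N+1$ elements. Let $Z_\nu$ consist of its last $N+1+c_0$ elements and $k+1$. Define $A',Z'_\nu$ symmetrically at the other end.
- Suppose instead that all intervals have at most $c_1$ elements and $P_\nu=\mathbb Z/d$. Let $A,A'$ be far apart intervals of length $N(c_1+1)+2$. Let $Z_\nu,Z'_\nu$ be their $c_1$-neighborhoods.

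For $\mu\ne\nu$, let $Z_\mu$ be $P_\mu$ with the next element added, and $Z'_\mu$ be $P_\mu$ with the preceding element added. A side equal to $\mathbb Z/d$ is left alone. The sets $Z_\nu$ and $Z'_\nu$ are disjoint intervals, so $G_Z$ and $G_{Z'}$ commute.

Write $P-A$ for the box obtained by deleting $A$ from $P_\nu$. Let $Q$ be the smallest box containing $P-A$ and $Z'$. Define $Q'$ symmetrically. Both are tame by induction.

Given $X\subset V_P\otimes\mathbb Q$, we claim that some $h\in G_Z$ moves $X$ into $V_{P-A}\otimes\mathbb Q$. Take $i\in P$ with $i_\nu\in A$, and follow $i,i+\mathbf 1,i+2\cdot\mathbf 1,\dots$ until it first leaves $P$. Summing (3.1) along the way gives $p_i\in V_Z$ with
$$e(i)=(e,p_i)\qquad\text{for all }e\in V_P.$$
Transferring the entries of $e$ over $A$ to an adjacent element of $P_\nu$ is therefore a correction of the kind allowed in Lemma 4.3(b). Using a cube in $Z\cap(P-A)$ proves the claim.

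Choose $h'\in G_{Z'}$ likewise. Since $h'\in G_Q$ and $h\in G_{Q'}$, equation (8.1) gives
$$h^{-1}\theta_Q(hX)=(hh')^{-1}\theta_Q(hh'X)=(hh')^{-1}\theta_{Q'}(hh'X)=h'^{-1}\theta_{Q'}(h'X).$$
So this class $\theta(X)$ depends on neither choice.

Each generator $t_j$ of $G_P$ either commutes with $G_Z$ and lies in $G_{P-A}$, or does the same for $Z',A'$. In the first case $h$ serves for $t_jX$ as well, and in the second $h'$ does. Hence $\theta$ is $G_P$-equivariant, and Lemma 8.1 applies. ∎

## 9. Tameness in the whole group

The last proof read the entries of a vector from outside the box. For $G$ there is no outside, and we use unimodularity instead. Fix a unimodular tuple of length $s$. All tuples in this section lie in its $G$-orbit.

For an interval $I\subset\mathbb Z/d$, write $G_I,V_I$ for the box with first side $I$ and all other sides $\mathbb Z/d$. The complement is $I^c$, and $\emptyset^c$ is read as the interval $[0,d-1]$. The groups $G_I$ and $G_{I^c}$ commute.

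The *label* of $I$ for $\mathbf e$ is the subgroup $\phi_{\mathbf e}(V_I)\subset\mathbb Z^s$. It is unchanged by $G_I$ and by $G_{I^c}$. Call $I$ *full* if its label is $\mathbb Z^s$. Put $c=c_0+2$. Call $J$ *good* if $|J|=c$ and both $J$ and $J^c$ are full.

Let $J$ be a full proper interval with at least $c$ elements, and let $A$ be its last two elements. By Lemma 4.3(b), some $h\in G_J$ moves $\mathbf e$ into $V_{A^c}$. This box is tame, so we obtain the class $h^{-1}\theta_{A^c}(h\mathbf e)$. For fixed $h$ it is $G_{J^c}$-equivariant.

Two disjoint full intervals give the same class, by the calculation in the last proof. For good $J$, comparison with $J^c$ shows that the class does not depend on $h$. We denote it by $\theta[J,\mathbf e]$.

Suppose that $I^c$ is full and $|I|\le20c$. By Lemma 4.3(a), there are $g\in G_{I^c}$ and $J\subset I^c$ with $J$ good for $g\mathbf e$. Call $(I,\mathbf e)$ *consistent* if all the resulting classes
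$$g^{-1}\theta[J,g\mathbf e]$$
coincide. We then write $\theta^I(\mathbf e)$ for their common value. It is $G_{I^c}$-equivariant. Consistency is only considered when $I^c$ is full.

It is enough to prove that $(\emptyset,\mathbf e)$ is consistent. For then, replacing $g$ by $g\kappa$ with $\kappa\in T$, we see that $T$ fixes $\theta^\emptyset(\mathbf e)$. Proposition 2.3 follows by Lemma 8.1.

Call $I$ *short* if $|I|\le2c$, and *long* if $9c\le|I|\le11c$.

**9.1. Lemma.** *A short pair is consistent if all long pairs whose labels contain its label are consistent.*

**9.2. Lemma.** *A long pair is consistent if all short pairs with strictly larger labels are consistent.*

These lemmas finish the proof. If there were an inconsistent short pair, we could choose one with maximal label, since $\mathbb Z^s$ is noetherian. The two lemmas would then produce one with a larger label.

**Proof of Lemma 9.1.** Let $Z_1,Z_2$ be the first and last $10c$ elements of $I^c$. Let $I_1,I_2$ be obtained by adding to $I$ the first, respectively last, $9c$ elements of $I^c$.

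By Lemma 4.3(a), choose $h_a\in G_{Z_a}$ so that $Z_a-I_a$ has the same label as $Z_a$ for $h_a\mathbf e$. Then $I_a^c$ is full for $h_a\mathbf e$.

For $h_1h_2\mathbf e$ the interval $(I_1\cup I_2)^c$ is full. Its group can therefore produce a good interval inside it, and so $\theta^{I_1}$ and $\theta^{I_2}$ agree at $h_1h_2\mathbf e$. Hence
$$\vartheta(\mathbf e):=h_1^{-1}\theta^{I_1}(h_1\mathbf e)=h_2^{-1}\theta^{I_2}(h_2\mathbf e)\tag{9.1}$$
is independent of choices.

Every generator of $G_{I^c}$ commutes with one $G_{Z_a}$ and lies in the corresponding $G_{I_a^c}$. So $\vartheta$ is $G_{I^c}$-equivariant. A good interval $J\subset I^c$ is disjoint from some $Z_a$, and then $\vartheta(\mathbf e)=\theta[J,\mathbf e]$. ∎

**Proof of Lemma 9.2.** If $I$ is full, all the classes in question agree with the one defined by $I$. Otherwise choose a prime $\ell$ and a surjection $\mathbb Z^s\to\mathbb F_\ell$ which kills the label of $I$. Composing it with $\phi_{\mathbf e}$ gives a nonzero functional $\psi=\psi_{\mathbf e}$.

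Write $\psi(j)=\psi(\delta_j)$. By (3.1), this function has sum zero along every coordinate line and along every diagonal $j+\mathbb Z\mathbf 1$.

Let $I_0$ be the middle $c$ elements of $I$. Applying an element of $G_I$, which does not affect consistency, we may assume that $I_0$ has the same label as $I$. Renumber $I_0^c$ as $[1,d-c]$.

The *slab* $i$ is the set of $j$ with $j_1=i$. Let $l$ and $l'$ be the first and last slabs on which $\psi$ is nonzero. The zero sums give $l<l'$. Call $\mathbf e$ *wide* if $l'\ge l+2$.

We use tuples in the $G_{I_0^c}$-orbit for which $\psi$ vanishes on all slabs within $3c$ of $I_0$. The $G_{I^c}$-orbit satisfies this with room to spare, and the detours below extend the range $[l,l']$ by at most two. We shall construct a $G_{I^c}$-equivariant class $\vartheta$.

*Wide tuples.* Let $Z_1=[1,l]$ and $I_1=I_0\cup[1,c]$. Choose $h_1\in G_{Z_1}$ which gives both $[1,c]$ and $[c+1,2c]$ the label of $Z_1$. For $h_1\mathbf e$, the interval $I_1^c$ is full, and the label of $I_1$ is strictly larger than that of $I$ for the original tuple. So $\theta^{I_1}(h_1\mathbf e)$ is defined.

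Define $Z_2=[l'-1,d-c]$, $I_2$ and $h_2$ symmetrically. Since $\mathbf e$ is wide, $Z_1$ and $Z_2$ are disjoint. Exactly as before, (9.1) defines $\vartheta(\mathbf e)$ independently of choices.

Let $t=t_j$ lie in slab $i$, and suppose that $\mathbf e$ and $t\mathbf e$ are wide. We claim that
$$\vartheta(t\mathbf e)=t\,\vartheta(\mathbf e).\tag{9.2}$$
Note that $t$ changes $\psi$ only on the slabs $i-1,i,i+1$.

(i) Suppose $i\ge l+2$. Then $t$ commutes with $G_{Z_1}$, and the same $h_1$ serves for both tuples. This proves (9.2). The case $i\le l'-2$ is symmetric. There remains the case $l=i-1$, $l'=i+1$, and then the same holds for $t\mathbf e$.

(ii) Suppose that $\psi(j')\ne0$ for some $j'$ in slab $i\pm1$ whose edge in another direction is disjoint from that of $j$. Then $t_{j'}$ commutes with $t$, and it extends the support of $\psi$ to slab $i\pm2$. Each of the three steps of $t=t_{j'}^{-1}t\,t_{j'}$ falls under (i).

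(iii) Otherwise, let $a,a'$ be the restrictions of $\psi$ to the slabs $i-1,i+1$, as functions of the other coordinates. Both are supported within distance one of $(j_2,\dots,j_N)$.

The zero sums in the first direction and along diagonals show that $a(y)-a'(y+\mathbf 1)$ is invariant under $y\mapsto y+\mathbf 1$. So it vanishes. Thus $a$ is supported on a product of two-element sets, and its line sums determine it up to a scalar. It follows that $\psi$ is a multiple of $(\delta_j,\cdot)$.

Let $\sigma_k$, $k\in\mathbb Z/d$, be the generators obtained from $t$ by varying the second edge. By Lemma 3.1(b), we can number them cyclically so that $t=\sigma_{d-1}$ and
$$\sigma_1\sigma_2\cdots\sigma_{d-1}=\sigma_2\cdots\sigma_{d-1}\sigma_d.$$
Write $\delta_k$ for their vanishing cycles, and apply the letters from right to left. Up to sign, the left word carries $\delta_{d-1}$ through the vectors $\delta_k+\dots+\delta_{d-1}$. The right word carries it through $\delta_{d-1}\pm\delta_d$ and $\delta_d$.

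All the intermediate tuples are wide. At every step except the first on the left, $\psi$ is not a multiple of the functional of the letter being applied. So all the other steps fall under (ii), and (9.2) follows for the remaining one.

*Tuples with $l'=l+1$.* Here the zero sums show that $\psi$ is invariant under diagonal translation in the last $n$ coordinates. In particular, in both slabs its support meets every edge of the second direction.

If $\psi(j)\ne0$, then $t_j\mathbf e$ is wide. Put $\vartheta(\mathbf e)=t_j^{-1}\vartheta(t_j\mathbf e)$. Two choices in different slabs, with disjoint second edges, give the same class by (i). Such pairs connect all choices, so $\vartheta(\mathbf e)$ is well defined.

Now (9.2) holds at such a tuple by definition if $\psi(j)\neq0$. If $\psi(j)=0$, conjugate $t_j$ by a commuting $t_{j'}$ with $\psi(j')\ne0$, and use the wide case. The same argument applies with $t_j^{-1}$ in place of $t_j$, and gives the same class. Hence $\vartheta$ is $G_{I^c}$-equivariant.

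Finally let $J\subset I^c$ be good for $\mathbf e$. Then $\psi$ is nonzero on $V_J$ and on $V_{J^c}$. So $\mathbf e$ is wide, and one of $Z_1,Z_2$ is disjoint from $J$. Therefore $\vartheta(\mathbf e)=\theta[J,\mathbf e]$, and the pair is consistent. ∎

## 10. Proof of the criterion

We enlarge the supply of tame groups in three steps.

**10.1. Lemma.** *A semidirect product $\Gamma_1\rtimes\Gamma_2\subset\Gamma$ of finitely generated tame groups is tame.*

**Proof.** It suffices to treat a group generated by finitely generated subgroups $S_1,S_2$ mapping onto $\Gamma_1,\Gamma_2$, and by a finite set $\Sigma\subset T$. Enlarge $\Sigma$ so that the generators of $S_2$ and their inverses conjugate the generators of $S_1$ into $\Sigma S_1$.

The $S_2$-conjugates of $\Sigma$ form a bounded set. With $S_1$ they generate a normal subgroup $S_1^+$. The set $S_1^+\cap T$ is bounded because $\Gamma_1$ is tame. The whole group meets $T$ in $(S_1^+\cap T)(S_2\cap T)$. ∎

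**10.2. Lemma.** *The group $\Gamma_X$ is tame whenever $\dim X\le r$.*

**Proof.** Let $e_i\in V$ be a basis of $X$. By $(*)$, choose mutually orthogonal hyperbolic pairs $f_i,f_i^*$ orthogonal to $X$. Let $F$ be the span of the $f_i$. The tuple $\mathbf e'=(e_i+f_i)$ is unimodular.

Up to commensurability, $\Gamma_{X+F}$ is the semidirect product of a unipotent normal subgroup and $\Gamma_{\mathbf e'}$. The unipotent factor is, again up to commensurability, an iterated semidirect product of cyclic groups. These lie in the one-parameter groups
$$z\mapsto(z,f_i)y-(-1)^n(z,y)f_i,\qquad y\in X+F,$$
where we have written the infinitesimal generator.

Write $y=(y+f')-f'$, with $f'$ from a further orthogonal hyperbolic pair. This places the cyclic group, up to finite index, in a product of two commuting cyclic groups. They are supported in the unimodular pairs $(f_i,y+f')$ and $(f_i,f')$. Now apply Lemma 10.1 repeatedly. ∎

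Let $D$ denote $\mathbb H$ if $n$ is odd, and one of $E_8(\pm1)$ if $n$ is even.

**10.3. Lemma.** *Let $L=L_0\oplus D\subset V$ be an orthogonal sum, with $L_0$ nondegenerate and containing $\mathbb H^{300}$. If $\Gamma_{L_0}$ is tame, so is $\Gamma_L$.*

**Proof.** Let $\mathcal W$ be the graph whose vertices are the embeddings of $D$ in $L$ preserving the pairing and $q$. Two are adjacent if they are orthogonal. By $(*)$, any five vertices have a common neighbor.

The group $\Gamma_L$ is transitive on vertices, on ordered edges and on ordered triangles. Indeed $E_8\oplus E_8(-1)=\mathbb H^8$, so by $(*)$ it suffices to compare two embeddings of $\mathbb H^k$ with $k\le24$. Again by $(*)$, a third embedding is orthogonal to both. Two orthogonal embeddings are related by an element of $SL_{2k}(\mathbb Z)$, which lies in $\Gamma_L$ by Corollary 4.2.

Choose a finitely generated $S_0\subset G$ mapping onto the vertex stabilizer $\Gamma_{L_0}$. Choose $t\in G$ whose image lies in $\Gamma_L$ and reverses an edge at that vertex.

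In the group $G^{\mathbb N}$ of sequences, let $T^b$ consist of the bounded sequences in $T$. By tameness it is normalized by $S_0^{\mathbb N}$. Put
$$\mathcal E=\langle S_0^{\mathbb N},t,T^b\rangle/T^b,$$
with $t$ a constant sequence. The image $\mathcal E_0$ of $S_0^{\mathbb N}$ maps isomorphically onto $\Gamma_{L_0}^{\mathbb N}$. We claim that $\mathcal E\to\Gamma_L^{\mathbb N}$ is injective.

Form the connected graph with vertices $\mathcal E/\mathcal E_0$ and edges the translates of $\{\mathcal E_0,t\mathcal E_0\}$. It maps to $\mathcal W^{\mathbb N}$, where adjacency is termwise.

Lift the stabilizer of the chosen edge to a finitely generated $S_1\subset S_0$. Tameness, applied to $\langle S_0,t^{-1}S_1t\rangle$, shows that $t^{-1}S_1^{\mathbb N}t\subset S_0^{\mathbb N}T^b$. So the map of graphs is bijective on the neighbors of each vertex, that is, it is a covering.

A constant triangle lifts to a triangle, because constant sequences in $T$ are bounded. By transitivity every triangle does. But any five vertices of $\mathcal W^{\mathbb N}$ have a common neighbor. So its loops are generated by loops of length at most five, and hence by triangles. The covering is therefore trivial, which proves the claim.

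Now consider a group generated by $S_0$, $t$ and finitely many elements of $T$. Any two vertices of $\mathcal W$ have a common neighbor, so $\Gamma_L$ has a set of representatives in $S_0tS_0tS_0$. For each generator, list in a sequence the corresponding Schreier generators of the kernel of $\rho$. By the claim this sequence is bounded. So the kernel is bounded. ∎

**Proof of Criterion 2.4.** Choose a complement $V_1$ to the radical of $V$, and write $V_1=\mathbb H^{300}\oplus V_2$ with $\mathbb H\subset V_2$.

For $n$ odd, $V_2$ is unimodular, and it splits off $\mathbb H$ as long as its rank is at least four.

For $n$ even, $V_2$ is even and indefinite, with cyclic discriminant group. By Nikulin [20, Corollary 1.13.5], it splits off $E_8(\pm1)$ with indefinite complement as long as its rank is at least $18$.

So $V_1$ is obtained from a lattice of rank less than $r$, containing $\mathbb H^{300}$, by adding copies of $D$. By Lemmas 10.2 and 10.3, the group $\Gamma_{V_1}$ is tame.

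Up to commensurability, $\Gamma$ is the semidirect product of its unipotent radical and $\Gamma_{V_1}$. The radical is an iterated semidirect product of cyclic groups, each supported in a subspace of dimension at most two. By Lemmas 10.1 and 10.2, the group $\Gamma$ is tame. ∎

This completes the proof of Theorem 2.1, and with it that of Theorem 1.2.

## 11. Remarks and open questions

**(A) Consequences.** For $d\ge d_0(n)$ the abelianization of $K_{d,n}$ is finitely generated. So is the preimage in $\Phi_{d,n}$ of every finitely generated subgroup of $\Gamma_{d,n}$. For even $n$, the squares of the meridians lie in $K_{d,n}$ and have infinitely many different vanishing cycles. Their classes in $H_1(K_{d,n})$ nevertheless span a group of finite rank, unlike those for quartic surfaces.

**(B) Small degrees.** We have made no attempt to keep $d_0(n)$ small, and the use of Theorem 5.2 gives no explicit generators. Is $K_{d,2}$ finitely generated for every $d\ge5$? What happens for cubic threefolds? One would also like a small generating set, as Putman [23] found for the Torelli group.

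**(C) Questions.** What is $H_1(K_{d,n})$? Is $K_{d,n}$ finitely presented for large $d$? Carlson and Toledo extended their largeness theorem to high powers of an ample line bundle on any projective manifold of dimension at least three. Our argument uses the symmetries of the Fermat polynomial, and we do not know whether Theorem 1.2 holds in that generality.
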